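\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\counterwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Flow}{Flow}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\Unf}{Unf}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
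\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}

\title{Orbifold flow categories over complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that flow categories made of complex oriented derived orbifolds have functorial homotopy types in modules over $MU$. In particular, Hamiltonian Floer theory lifts to complex cobordism on every closed symplectic manifold. The construction rests on a virtual fundamental class in $MU$ which is coherently compatible with products, and this in turn on a functorial resolution of singularities which commutes with products. It also follows that complex bordism is a multiplicative retract of complex derived orbifold bordism.
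\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we construct Floer homotopy types over complex cobordism when the moduli spaces have orbifold points. Recall that a flow category assigns to each pair of objects a moduli space $\X(p,r)$, whose boundary faces are the products $\X(p,q)\times\X(q,r)$. When these are stably complex manifolds, the method of Cohen, Jones and Segal \cite{CJS} produces an $MU$-module. This case is now well understood. Abouzaid and Blumberg \cite{AB24} arrange flow categories into a stable $\infty$-category. Hedenlund and Oldervoll \cite{HO}, using the quasi-unital inner Kan spaces of \cite{Old}, identify its manifold variants with categories of twisted presheaves, among them modules over Thom spectra.

On a general closed symplectic manifold, sphere bubbles have automorphisms and the moduli spaces are only \emph{derived orbifolds}, that is, zero sets of sections of vector bundles on orbifolds. To get a module over a familiar ring, one needs virtual fundamental classes in that ring which respect products. This has been achieved for the rationals (see \cite{Par16}), for Morava $K$-theories \cite{AB21}, and for the integers \cite{BX22b,Rez,BX26}. For $MU$, the closest result is due to Abouzaid and Bai \cite{ABai}. By resolving the singularities of zero sets, they split the map from complex bordism to derived orbifold bordism as a map of homology theories. Their resolutions do not commute with products, and for this reason they leave open both a multiplicative splitting and the Floer homotopy type over $MU$ \cite[\S1.3, \S1.5]{ABai}. The goal of this paper is to construct both.

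We now state the results in the order in which they are proved. A \emph{variety} is a reduced separated scheme of finite type over $\C$.

\begin{theorem}\label{thm:res}
One can assign to each variety $X$ a projective birational morphism $R(X)\to X$ from a smooth variety, in such a way that:
\begin{enumerate}
\item $R(W)=W\times_X R(X)$ for every smooth morphism $W\to X$.
\item $R(X\times Y)=R(X)\times R(Y)$ for all $X$ and $Y$.
\end{enumerate}
\end{theorem}

Koll\'ar \cite[3.4.4]{Kol} points out that a functorial resolution whose exceptional divisor has simple normal crossings should not commute with products. We put no such condition on the exceptional divisor.

A \emph{complex orientation} of a derived orbifold $\X$ is an equivalence $T\X\simeq I+v$, where $I$ is a complex virtual bundle of rank zero and $v$ is a real virtual vector space. Oriented derived orbifolds form a symmetric monoidal $\infty$-category $\cK^U$, whose morphisms include open embeddings and stabilizations (see Definition~\ref{def:or}). We write $Z$ for the coarse zero set of $\X$, and $\Gamma_c(Z)$ for its compactly supported cohomotopy spectrum.

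\begin{theorem}\label{thm:vfc}
There is a symmetric monoidal natural transformation
\[
\theta_{\X}\colon S^v\wedge\Gamma_c(Z)\to MU
\]
of functors on $\cK^U$, whose restriction to manifolds is the usual fundamental class.
\end{theorem}

Let $d\Omega^U_*(S)$ denote the bordism groups of stably complex derived orbifolds with compact zero set and a map to the CW complex $S$, as in \cite{Par23,ABai}.

\begin{cor}\label{cor:split}
The map $MU_*(-)\to d\Omega^U_*(-)$ has a left inverse which is a map of multiplicative homology theories. In particular, $MU_*$ is a retract of $d\Omega^U_*$ as a graded ring.
\end{cor}

Let $\Flow$ be the semi-simplicial set of complex oriented derived orbifold flow simplices (see Definition~\ref{def:flow}). Its vertices are flow categories and its edges are flow bimodules. Each object $p$ of a flow category carries a virtual vector space $V_p$ and a real number $a(p)$, which does not decrease along the flow.

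\begin{theorem}\label{thm:flow}
There is a semi-simplicial map $\cF\colon\Flow\to\Mod_{MU}$ with the following properties.
\begin{enumerate}
\item Its value on a flow category is a limit $\lim_{c\to\infty}\cF_c$, where $\cF_c$ has one cell $MU\wedge S^{V_p}$ for each object $p$ with $a(p)<c$. If $\X(p,r)$ has zeros but no boundary, the cell of $p$ is attached to that of $r$ by $\pm$ the image of $[\X(p,r)]$ in $MU_*$.
\item It takes diagonal bimodules to equivalences.
\end{enumerate}
\end{theorem}

The limit in (1) is the Novikov completion. Property (2) says that $\cF$ is quasi-unital in the sense of \cite{Old,Tan}, which gives the following.

\begin{cor}\label{cor:ham}
The map $\cF$ induces a functor to $\Mod_{MU}$ from the Abouzaid--Blumberg $\infty$-category of complex oriented derived orbifold flow categories with finitely many objects. In particular, every nondegenerate Hamiltonian on a closed symplectic manifold has a Floer homotopy type in $\Mod_{MU}$. Up to equivalence, it does not depend on the choices made in constructing the flow category.
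\end{cor}

Two limitations should be mentioned. The resolution $R$ is obtained from Zorn's lemma. We fix it once and for all, and $\theta$ and $\cF$ may depend on it. Also, \cite{ABai} asks for a splitting with respect to an $E_\infty$-structure on derived orbifold bordism which is announced there. Theorem~\ref{thm:vfc} includes all symmetries and higher coherences, but we do not compare it with that structure.

Several ideas below are borrowed. Perturbing by equivariant polynomials and keeping the zeros with trivial isotropy is due to Fukaya and Ono \cite{FO}, and was developed by Bai and Xu \cite{BX22a}. The underlying notion of general position goes back to Bierstone \cite{Bie} and Field \cite{Fie}. Resolving the resulting zero sets is the idea of \cite{ABai}, and gluing virtual classes as sections of a sheaf follows \cite{Par16}.

\subsection*{Organization}
\begin{itemize}
\item In Section~\ref{sec:res} we prove Theorem~\ref{thm:res} and extend $R$ to families of analytic spaces.
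\item In Section~\ref{sec:dorb} we define $\cK^U$ and reduce Theorem~\ref{thm:vfc} to a local problem.
\item In Section~\ref{sec:models} we solve the local problem by holomorphic methods.
\item In Section~\ref{sec:collars} we attach collars and prove Corollary~\ref{cor:split}.
\item In Section~\ref{sec:flow} we prove Theorem~\ref{thm:flow} and Corollary~\ref{cor:ham}.
\end{itemize}

\section{Resolution of singularities and products}\label{sec:res}

We use the following form of Hironaka's theorem \cite[Theorem 3.36]{Kol}. To each variety one can assign a sequence of blow-ups, with centres over the singular locus, which ends in a smooth variety and commutes step by step with smooth surjections.

Normalization commutes with smooth base change and with products. Until the end of the proof of Theorem~\ref{thm:res}, we therefore take all varieties to be resolved to be normal.

\begin{definition}
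A \emph{polarized resolution} of $X$ is a projective birational morphism $\pi\colon\widetilde X\to X$ with $\widetilde X$ smooth, together with an effective $\mathbb{Q}$-divisor $D$ lying over the singular locus of $X$, such that $-D$ is $\pi$-ample.
\end{definition}

Write $D=\sum a_\Gamma\Gamma$, and let $\cI_m\subset\cO_X$ be the ideal of functions with $\ord_\Gamma\geq ma_\Gamma$ for all $\Gamma$. For sufficiently divisible $m$, the variety $\widetilde X$ is the blow-up of $\cI_m$, and $\cI_m\cO_{\widetilde X}=\cO(-mD)$. A polarized resolution is thus determined, up to unique isomorphism, by the valuations $\ord_\Gamma$ and their coefficients. Polarized resolutions pull back along smooth morphisms, and they descend along smooth covers because the ideals $\cI_m$ do. The product of two is polarized by $D\times\widetilde X'+\widetilde X\times D'$.

\begin{definition}
A class $\cU$ of normal varieties is \emph{saturated} if:
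\begin{enumerate}
\item It contains the point and is closed under products.
\item It contains every variety with a smooth morphism to a member of $\cU$.
\item It contains every variety covered by images of smooth morphisms from members of $\cU$.
\end{enumerate}
A \emph{multiplicative resolution} on $\cU$ assigns a polarized resolution $R(X)$ to each $X\in\cU$, compatibly with smooth pullbacks and products.
\end{definition}

Every normal variety $W$ has a largest open subset $W_\cU$ in $\cU$, which contains the smooth locus. For a smooth morphism $f\colon W\to X$ and any $Y$, we have
\begin{equation}\label{eq:locus}
W_\cU=f^{-1}(X_\cU),\qquad (X\times Y)_\cU=X_\cU\times Y_\cU .
\end{equation}
The first equality is immediate. For the second, suppose $(x,y)\in(X\times Y)_\cU$. This open set also contains some $(x,y')$ with $y'$ a smooth point. The projection to $X$ is smooth there, so $x\in X_\cU$, and likewise $y\in Y_\cU$.

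\begin{lem}\label{lem:extend}
Let $R$ be a multiplicative resolution on $\cU$, and let $X$ be irreducible. Then $R(X_\cU)$ extends to a polarized resolution $R_X$ of $X$ such that $f^*R_X=g^*R_X$ for any two smooth morphisms $f,g\colon W\to X$.
\end{lem}
\begin{proof}
Choose a sufficiently divisible $m$ for $R(X_\cU)$, and let $\cJ$ be the largest ideal on $X$ extending $\cI_m$. Let $X_1$ be the blow-up of $\cJ$. It is smooth over $X_\cU$. Resolve $X_1$ by the functorial sequence of blow-ups, and let $D_0,D_1,\dots,D_r$ be the total transforms of the exceptional divisors, starting with that of $\cJ$. For rational $1\gg\epsilon_1\gg\dots\gg\epsilon_r>0$, the divisor $\frac1mD_0+\sum_{i\geq1}\epsilon_iD_i$ is a polarization extending the given one. This defines $R_X$.

To compare $f$ and $g$, we may assume that $W$ is connected, of relative dimension $d$. After adding to $W$ a copy of $X\times\mathbb{A}^d$ on which both maps are the projection, $f$ and $g$ are surjective. By \eqref{eq:locus} and flat base change, $f^*\cJ$ and $g^*\cJ$ are both the largest extension of the ideal $\cI_m$ of $R(W_\cU)$. The blow-up $W_1$ of this ideal therefore has two smooth surjections to $X_1$. Both pull the sequence of blow-ups of $X_1$ back to that of $W_1$. Hence the two resolutions of $W$ agree, and $f^*D_i=g^*D_i$ for all $i$.
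\end{proof}

A variety can be a product in several ways, and the next lemma is what allows us to ignore this. For a closed point, put $e(x)=\dim T_xX-\dim_xX$. This number is additive in products and invariant under smooth morphisms. It is non-negative, and vanishes precisely at smooth points.

\begin{lem}\label{lem:agree}
In the situation of Lemma~\ref{lem:extend}, assume that $e$ has a constant value $e_0$ on $X\setminus X_\cU$. Let $U,U'\in\cU$, and let $f\colon W\to U\times X^k$ and $g\colon W\to U'\times X^{l}$ be smooth. Then
\[
f^*\bigl(R(U)\times R_X^k\bigr)=g^*\bigl(R(U')\times R_X^{l}\bigr).
\]
\end{lem}
\begin{proof}
Let $D_f$ and $D_g$ be the two divisors. By symmetry, it suffices to show that each component $\Gamma$ of $D_f$ occurs in $D_g$, as a valuation, with the same coefficient. For this it is enough that the two polarized resolutions agree near one point of the image of $\Gamma$ in $W$.

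The component $\Gamma$ comes from a divisor over one factor of $U\times X^k$, and dominates a component of the product of the others. Its image therefore contains a point $w$ such that all but one of the coordinates of $f(w)$ are smooth points. If $w\in W_\cU$, we are done, because both sides restrict to $R(W_\cU)$ by \eqref{eq:locus}.

Otherwise the remaining coordinate of $f(w)$ lies in $X\setminus X_\cU$, so $e(w)=e_0$. By \eqref{eq:locus}, some coordinate of $g(w)$ also lies in $X\setminus X_\cU$. It accounts for all of $e(w)$, so the other coordinates of $g(w)$ are smooth points. Near $w$, both sides are thus pullbacks of $R_X$ along smooth morphisms to $X$, and they agree by Lemma~\ref{lem:extend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
The smooth varieties form a saturated class, with the identity as multiplicative resolution. A union of a chain of saturated classes is saturated, since varieties are quasi-compact. By Zorn's lemma there is a maximal pair $(\cU,R)$.

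Suppose some irreducible $X$ is not in $\cU$. Remove from $X$ the closed subset of $X\setminus X_\cU$ on which $e$ exceeds its minimum over $X\setminus X_\cU$. Then $X$ is still not in $\cU$, and Lemma~\ref{lem:agree} applies. Let $\cU'$ be the class of varieties having a smooth cover by varieties $W_i$ which admit smooth morphisms to products $U_i\times X^{k_i}$ with $U_i\in\cU$. This class is saturated and contains $\cU$ and $X$. Give $W_i$ the pullback of $R(U_i)\times R_X^{k_i}$. By Lemma~\ref{lem:agree}, these agree on fibre products, so they descend, and the result is independent of the cover. Compatibility with smooth pullbacks and products can be checked on covers, where it holds by construction. This extends $R$ to $\cU'$, contradicting maximality.
\end{proof}

We call a reduced complex space \emph{locally algebraic} if it is locally isomorphic to open subsets of varieties.

\begin{cor}\label{cor:analytic}
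The resolution $R$ extends to locally algebraic complex spaces, compatibly with open embeddings and products. Moreover, let $\phi_t\colon N\to N'$ be a continuous family of open embeddings, indexed by a manifold with corners $T$. Assume that $\phi$ is smooth on $T\times(N\setminus\Sigma)$, for a nowhere dense analytic set $\Sigma$ containing the singular locus. Then the lift $\widetilde\phi\colon T\times R(N)\to R(N')$ is smooth.
\end{cor}
\begin{proof}
Let $\phi$ be an analytic isomorphism between germs of normal varieties. By Artin approximation \cite[Corollaries 2.1 and 2.6]{Art}, for each $n$ there is a common \'etale neighbourhood which induces $\phi$ modulo $\mathfrak m^n$. Hence $\phi$ preserves each $\cI_m$ modulo $\mathfrak m^n$ for all $n$, and so preserves $\cI_m$ by Krull's intersection theorem. The resolutions and their divisors therefore glue.

Locally on $N'$, choose $m$ and generating sections $g_0,\dots,g_r$ of $\cO(-mD')$ which embed $R(N')$ in $N'\times\mathbb P^r$. Let $h$ be a local equation for $mD$ on $R(N)$. Since $\widetilde\phi_t^*D'=D$, the functions $(g_j\circ\widetilde\phi_t)/h$ are holomorphic without common zero for each $t$. These functions, and the coordinates of the map to $N'$, are jointly smooth away from the preimage of $\Sigma$. By the Cauchy formula on discs whose boundaries avoid this preimage, they are jointly smooth everywhere.
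\end{proof}

\section{Derived orbifolds and fundamental classes}\label{sec:dorb}

Orbifolds are smooth, separated and second countable. They need not be effective, and they have no boundary unless we say so. We write $|X|$ for the coarse space. A \emph{derived orbifold} $\X=(X,E,s)$ is an orbifold with a smooth vector bundle and a continuous section. Its zero set is $Z=Z(s)\subset|X|$, and its tangent bundle is $T\X=TX-E$.

\begin{definition}\label{def:stab}
A \emph{stabilization} of $\X$ is a derived orbifold $(X',E',s')$ with a representable submersion $\pi\colon X'\to X$, an inclusion $\pi^*E\subset E'$, and a smooth section $\tau$ of $E'$, such that:
\begin{enumerate}
\item $s'=\pi^*s+\tau$.
\item The image $\bar\tau$ of $\tau$ in $E'/\pi^*E$ is transverse to zero, and $\pi$ restricts to an isomorphism $\bar\tau^{-1}(0)\to X$.
\item $\tau$ vanishes on $\bar\tau^{-1}(0)$.
\end{enumerate}
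\end{definition}

The basic example is the total space of a vector bundle $N$ on $X$, with $E'=\pi^*(E\oplus N)$ and $\tau$ the tautological section. Stabilizations compose, with $\tau''=\pi'^*\tau+\tau'$, and they do not change the zero set. Along $X$ we have splittings $TX'=TX\oplus N$ and $E'=E\oplus d\tau(N)$, where $N=\ker d\pi$. These identify $T\X'$ with $T\X$, compatibly with composition and products.

\begin{definition}\label{def:or}
Let $\cK$ be the $(2,1)$-category of derived orbifolds in which a morphism $\X\to\X'$ consists of a real vector space $L$ and a germ along $Z\times0$ of a stabilization of $\X\times L$, openly embedded in $\X'$. It is symmetric monoidal under products.

Let $\Or(\X)$ be the space of triples $(v,I,T\X\simeq I+v)$, where $v$ is a real virtual vector space and $I$ is a complex virtual bundle of rank zero. Here virtual bundles are points in the group completion of the topological groupoid of orbifold vector bundles on the zero locus. Orientations pull back along morphisms, with $v=v'-L$. We write $\cK^U\to\cK$ for the right fibration classified by the lax symmetric monoidal presheaf $\Or$.
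\end{definition}

For a map $f\colon S\to T$ of locally compact Hausdorff spaces, write $\Gamma_c(S/T)$ for the sheaf of spectra $f_!\Sph$ on $T$. We use the following standard parts of the six functor formalism \cite{Vol}.
\begin{itemize}
\item $\Gamma_c(-/T)$ is covariant for open embeddings and contravariant for proper maps. It commutes with base change in $T$, and takes products over $T$ to smash products.
\item It takes open covers to colimits, and an open set with its closed complement to a cofibre sequence. Also $\Gamma_c([0,\infty))=0$.
\item For a smooth submersion $M\to T$, Atiyah duality identifies $\Gamma_c(M/T)$ with the fibrewise Thom spectrum of $-T_{M/T}$, naturally for open embeddings, base change and products.
\end{itemize}
Suppose $T_{M/T}\simeq I+v$, with $I$ complex of rank zero and $v$ pulled back from $T$. The tautological $E_\infty$-orientation of $MU$ then gives the \emph{fundamental class}
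\begin{equation}\label{eq:fund}
S^v\wedge\Gamma_c(M/T)\to MU,
\end{equation}
with the same naturality.

A morphism in $\cK$ embeds a neighbourhood of $Z\times0$ in $Z\times L$ as an open subset of $Z'$. The fibrewise convex neighbourhoods are cofinal, and $\Gamma_c$ of each of them is $S^{-L}\wedge\Gamma_c(Z)$. This makes $S^v\wedge\Gamma_c(Z)$ a symmetric monoidal functor on $\cK^U$. Hence
\[
\Phi(\X)=\Map(S^v\wedge\Gamma_c(Z),MU)
\]
is a lax symmetric monoidal presheaf, and Theorem~\ref{thm:vfc} asks for a monoidal map $\ast\to\Phi$ from the terminal presheaf.

Each open subset $U\subset Z$ determines a subobject $\X|_U$. The \emph{stalk} of a presheaf at $x\in Z$ is the colimit of its values on $\X|_U$ over all $U\ni x$.

\begin{lem}\label{lem:local}
Let $\cH$ be a lax symmetric monoidal presheaf on $\cK^U$ with contractible stalks. Then every monoidal map $\cH\to\Phi$ factors uniquely through a monoidal map $\ast\to\Phi$. The same holds on the full subcategory of manifolds.
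\end{lem}
\begin{proof}
The subobjects $\X|_U$ are stable under pullback, so open covers of zero sets generate a Grothendieck topology. The presheaf $\Phi$ is a sheaf. The value of a presheaf on the sieve generated by an open cover is the usual \v Cech limit, so sheafification commutes with restriction to the open subsets of any $Z$. Each $Z$ is metrizable and locally of finite dimension, so equivalences of sheaves on it are detected on stalks \cite[7.2.3.6 and 7.2.1.17]{HTT}. Thus $\cH\to\ast$ becomes an equivalence after sheafification.

Taking the product with a fixed object preserves open covers and their intersections. Sheafification is therefore compatible with Day convolution, and induces a localization of commutative algebras \cite[2.2.1.9]{HA}. These algebras are the lax symmetric monoidal presheaves, and the claim follows.
\end{proof}

\section{Holomorphic models}\label{sec:models}

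In this section, we construct a presheaf $\cH$ to which Lemma~\ref{lem:local} applies. Its points are holomorphic structures on a stabilization, together with a sufficiently large family of holomorphic sections. Such data need not exist globally.

Let $V$ and $W$ be complex representations of a finite group $G$. The equivariant polynomial maps $V\to W$ have a finite set of generators $P_1,\dots,P_k$ over the invariant polynomials. Since $V\to V/G$ is finite, the $P_i$ also generate the coherent analytic sheaf of equivariant holomorphic maps on $V/G$. In particular, their values at $y$ span $W^{G_y}$.

\begin{definition}
A holomorphic section $u$ of a vector bundle on a complex orbifold is \emph{stable} if the following holds in a linear chart centred at any zero. Every equivariant holomorphic germ $V\to W$ has the form $du(\xi)+\alpha u$, for equivariant holomorphic germs $\xi\colon V\to V$ and $\alpha\colon V\to\operatorname{End}(W)$.

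The \emph{main part} $Z^{\mathrm m}(u)$ is the closure, in the coarse zero set, of the zeros with trivial isotropy. We regard it as a reduced complex space.
\end{definition}

At a point with trivial isotropy, stability means transversality. Hence $Z^{\mathrm m}(u)$ has the expected dimension. A product of stable sections is stable, because the generators $P_i$ for the two factors together generate for the product, and
\[
Z^{\mathrm m}(u\times u')=Z^{\mathrm m}(u)\times Z^{\mathrm m}(u').
\]
A holomorphic stabilization of $u$ has the form $(y,n)\mapsto(u(y),n)$ in suitable coordinates. It is therefore stable, with the same main part.

Below, $T$ denotes a simplex, or the product of a simplex with an interval. A \emph{holomorphic family} over $T$ is a submersion with a vector bundle, together with product charts whose transition maps are smooth and fibrewise holomorphic. The next proof is the homotopy method of singularity theory \cite{Mat}.

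\begin{lem}\label{lem:trivial}
Let $u_t$ be a smooth family of stable sections on a holomorphic family over $T$. Near any zero of $u_{t_0}$, there is a smooth family of equivariant holomorphic coordinate changes carrying the zero set of $u_{t_0}$ to that of $u_t$.
\end{lem}
\begin{proof}
We work on a small invariant ball $U\subset V$. By Cartan's theorem B, the $P_i$ define a surjection of Fr\'echet spaces $(\cO(U)^G)^k\to\cO(U,W)^G$. Smooth families lift along such a surjection \cite[Chapters 43--44]{Tre}.

Write $P_i=du_{t_0}(\xi_i)+\alpha_iu_{t_0}$, and put $P_i^t=du_t(\xi_i)+\alpha_iu_t$. Then $P_i^t=\sum m_{ij}(t)P_j$ for a smooth family of matrices of invariant functions, and we may take $m(t_0)=1$. After shrinking, $m(t)$ is invertible. Expanding the derivatives of $u_t$ in the $P_j$, and then in the $P_i^t$, gives
\[
\partial u_t/\partial t_\nu=du_t(\xi^t_\nu)+\alpha^t_\nu u_t
\]
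with $\xi^t_\nu$ and $\alpha^t_\nu$ smooth in $t$. Lift each line segment from $t_0$ using the vector fields $\partial/\partial t_\nu-\xi^t_\nu$. Along the lifts $u$ satisfies a linear differential equation, so the resulting flow preserves the zero set.
\end{proof}

\begin{cor}\label{cor:family}
If each $Z^{\mathrm m}(u_t)$ is locally algebraic, then the resolutions $R(Z^{\mathrm m}(u_t))$ are the fibres of a canonical holomorphic family of manifolds $M\to T$, and $M$ maps properly to the total zero set. The formation of $M$ commutes with base change, open embeddings, holomorphic stabilizations and products.
\end{cor}
\begin{proof}
Lemma~\ref{lem:trivial} provides local trivializations, and properness can be checked in these. The transition maps are smooth on the locus with trivial isotropy, so they lift smoothly by Corollary~\ref{cor:analytic}. The same corollary gives the compatibilities.
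\end{proof}

An isomorphism between two resolutions of the same space is unique when it exists. The identifications in Corollary~\ref{cor:family} are therefore automatically associative and symmetric.

\begin{definition}
A \emph{model} for $\X$ over $T$ consists of:
\begin{enumerate}
\item A real vector bundle $L$ and a complex vector bundle $H$ on $T$.
\item A germ along $Z\times T$ of a stabilization $(Y,F,s_Y)$ of $\X\times L$.
\item A structure of holomorphic family over $T$ on $(Y,F)$, such that $\dim_\C Y_t-\rk_\C F=\rk_\C H$. The section $s_Y$ need not be holomorphic.
\end{enumerate}
A morphism of models consists of a complex vector bundle $K$ on $T$, isomorphisms $L'\cong L\oplus K$ and $H'\cong H\oplus K$, and a structure on $Y'$ of stabilization of $Y\times_TK$. We require that its data $\pi$, $\pi^*F\subset F'$ and $\tau$ are fibrewise holomorphic, and that the composite stabilization of $\X\times L'$ is the given one. We write $\bH(\X;T)$ for the resulting category.
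\end{definition}

A model determines a family of orientations of $\X$, namely
\begin{equation}\label{eq:modelor}
v=H-L,\qquad I=T_{Y/T}-F-H,
\end{equation}
and a morphism of models identifies these.

\begin{definition}\label{def:unfolding}
An \emph{unfolding} of a model consists of a complex vector bundle $B$ on $T$, a smooth section $u$ of $F$ on $Y\times_TB$ which is fibrewise holomorphic and affine in $B$, and a closed set $A\subset|Y|\times_TB$. These are germs in $Y$, but are defined on all of $B$. We require:
\begin{enumerate}
\item Each $u_t$ is stable, and $Z^{\mathrm m}(u_t)$ is locally algebraic.
\item For each $y\in Y$ there is a $b$ with $u(y,b)=s_Y(y)$.
\item $A$ contains the closed set $A_u$ of pairs $(y,b)$ such that the segment from $s_Y(y)$ to $u(y,b)$ contains $0$.
\item If $s_Y(y)\neq0$, the fibre $A_y$ satisfies $\Gamma_c(A_y)=0$.
\end{enumerate}
A morphism of unfoldings is a decomposition $B'=B\oplus K'$ such that $u'$ is the pullback of $u$ and $A'\supset A\times_TK'$.
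\end{definition}

The set $A_u$ contains both the zero set of $u$ and $Z(s_Y)\times_TB$. It will let us move a class from the first to the second, without approximating $s_Y$ by holomorphic sections.

\begin{lem}\label{lem:half}
If $u$ satisfies (2), then $A=A_u$ satisfies (4).
\end{lem}
\begin{proof}
The fibre is the preimage of the ray $\R_{\leq0}\,s_Y(y)$ under the affine map $u(y,-)$. If it is nonempty, the image of this map contains a point of the ray as well as $s_Y(y)$, hence the whole line. The fibre is then homeomorphic to some $[0,\infty)\times\R^j$.
\end{proof}

Unfoldings push forward along morphisms of models: replace $u$ by $\pi^*u+\tau$, and $A$ by the image of $A\times_TK$. Condition (3) is preserved because a segment from $s_{Y'}$ to $\pi^*u+\tau$ can contain $0$ only where $\bar\tau=0$. We write $\bU(\X;T)\to\bH(\X;T)$ for the resulting cocartesian fibration, and $\Unf(h)$ for its fibre over a model $h$.

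Models and unfoldings pull back along maps of $T$ and along morphisms in $\cK$. They also have products over $T$, with closed set $A\times_TA'$. (This is the reason for allowing $A$ to be larger than $A_u$.) Taking classifying spaces, and realizing over $T=\Delta^\bullet$, we get maps of lax symmetric monoidal presheaves on $\cK$
\[
|\bU|\to|\bH|\to\Or .
\]
Let $\cH$ be the presheaf on $\cK^U$ given by the fibres of the composite.

\begin{prop}\label{prop:class}
There is a monoidal map $\cH\to\Phi$. On models of manifolds with $F=0$ and $B=0$, it is given by the fundamental class.
\end{prop}
\begin{proof}
Fix an unfolded model over $T$. For a locally compact space $S$ over $|Y|$, put
\[
\BB(S)=\colim_U\Map\bigl(S^{H\oplus B}\wedge\Gamma_c(S|_U/T),MU\bigr),
\]
where $U$ runs over the neighbourhoods of $Z\times T$ in $|Y|$. This depends only on the germ of $S$, and is covariant for proper maps. Let $M$ be the family which Corollary~\ref{cor:family} assigns to $u$. We have a diagram
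\begin{equation}\label{eq:zigzag}
\ast\to\BB(M)\to\BB(A)\leftarrow\BB(Z(s_Y)\times_TB)\leftarrow\Map\bigl(S^{H-L}\wedge\Gamma_c(Z),MU\bigr),
\end{equation}
where the last mapping space is also taken in sheaves on $T$. The first map is \eqref{eq:fund}, for the rank zero complex virtual bundle $T_{M/T}-H-B$. The next two are induced by proper maps. The last is restriction along the open embedding $Z(s_Y)\subset Z\times L$.

The third map is an equivalence. Indeed, by (4) and base change, the complement of $Z(s_Y)\times_TB$ in $A$ has vanishing $\Gamma_c$ over $|Y|$, and so over $T$. The fourth is an equivalence because fibrewise convex neighbourhoods are cofinal in $Z\times L$.

Under a morphism of unfolded models, the spaces $M$ and $Z(s_Y)\times_TB$ are multiplied by $K\oplus K'$, while $A$ is multiplied by $K\oplus K'$ and then enlarged. The same bundle is added to $H\oplus B$. Under products, all three spaces are multiplied. Under base change and morphisms of $\cK$, they are pulled back or restricted. For $M$, all of this is Corollary~\ref{cor:family}. By the naturality of $\Gamma_c$ and of \eqref{eq:fund}, the diagram \eqref{eq:zigzag} is therefore a diagram of lax symmetric monoidal functors of $\X$ and its unfolded model, naturally in $T$. Inverting the two equivalences gives a monoidal section of the last term. As $T$ is contractible, this term is the value of $\Phi$ at the orientation \eqref{eq:modelor}. Realizing over $\Delta^\bullet$ gives the map.

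If $\X$ is a manifold, $F=0$ and $B=0$, then $M=A=Y$ is open in $X\times L$, and the last claim follows.
\end{proof}

It remains to compute stalks. Fix $x\in Z$ with isotropy group $G$. Since $T$ is compact, the stalks $\bH_x(T)$ and $\bU_x(T)$ consist of $G$-equivariant germs along $\{x\}\times T$.

\begin{lem}\label{lem:unf}
The map $|\bU_x|\to|\bH_x|$ is an equivalence.
\end{lem}
\begin{proof}
Let $h$ be a germ of a model over $\Delta^k$. Cover $\Delta^k$ by finitely many open sets over which $(Y,F)$ has equivariant linear holomorphic coordinates. Choose a subordinate partition of unity $\beta_i$, and polynomial generators $P_{ij}$ in the $i$th chart. Put $w=\sum b_{ij}\beta_iP_{ij}$, where the $b_{ij}$ are the coordinates of a trivial bundle $B_0$.

Fix $t$. For any affine holomorphic family $u$ and any $\lambda\neq0$, the section $u+\lambda w$ on $Y_t\times B_t\times B_0$ satisfies (1) and (2) of Definition~\ref{def:unfolding}. To see this, pick $i$ with $\beta_i(t)>0$. Locally, all other terms are combinations of the $P_{ij}$ with invariant holomorphic coefficients, and can be absorbed into the coordinates $b_{ij}$. The section then becomes $\sum_jb_{ij}P_{ij}$. This is algebraic, and it is stable because its $b$-derivatives are the generators. Its values at $y$ fill $F_y^{G_y}$, which contains $s_Y(y)$.

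By the Bousfield--Kan formula, the map in the lemma is the realization, over $n$ and $k$, of the maps
\[
\coprod_{h_0\to\dots\to h_n}|\Unf(h_0)|\to N_n\bH_x(\Delta^k).
\]
For fixed $n$, this is a map from a simplicial space to a simplicial set. It suffices to show that its pullback to each simplex has contractible realization. For a $k$-simplex with $h_0=h$, the pullback is
\[
[m]\mapsto\coprod_{\gamma\colon[m]\to[k]}|\Unf(\gamma^*h)| .
\]
Using Lemma~\ref{lem:half}, write $(B,u)$ for $(B,u,A_u)$. We have
\[
(B,u,A)\leftarrow(B,u)\to(B\oplus B_0,u)\sim(B\oplus B_0,w)\leftarrow(B_0,w).
\]
The arrows are natural transformations. The symbol $\sim$ is the simplicial homotopy $(1-\lambda)u+\lambda w$, where $\lambda$ runs over the simplicial maps $\Delta^m\to\Delta^1$. It consists of unfoldings by the previous paragraph. The identity of the pullback is thus homotopic to a map which factors through $\Delta^k$.
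\end{proof}

\begin{lem}\label{lem:stalk}
The map $|\bH_x|\to\Or_x$ is an equivalence. If $\X$ is a manifold, the same holds for the subcategory of models with $F=0$.
\end{lem}
\begin{proof}
Choose a linear chart for $(X,E)$ at $x$, given by real representations $V$ and $W$. The category $\bH_x(T)$ does not depend on $s$, because $s_Y$ is determined by the other data.

We first linearize. Given a model over $T$, choose charts for $Y$ centred along $\{x\}\times T$. For $\lambda\in[0,1]$, replace the transition maps of $Y$, the projection $\pi$ and the section $\tau$ by their rescalings $\lambda^{-1}f(\lambda y)$. Replace the transition matrices of $F$ and the inclusion $W\to F$ by $f(\lambda y)$. This is deformation to the normal cone. It is independent of the charts and applies equally to morphisms, so it gives a functor $\bH_x(T)\to\bH_x(T\times[0,1])$, natural in $T$. It is the identity at $\lambda=1$, and at $\lambda=0$ all data become linear. Hence $|\bH_x|$ deformation retracts onto the realization of the linear models and linear morphisms.

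A linear model consists of bundles $L$ and $H$, a real $G$-bundle $N$, complex $G$-bundles $Y$ and $F$ with $\rk Y-\rk F=\rk H$, and real isomorphisms
\begin{equation}\label{eq:linear}
V\oplus L\oplus N\cong Y,\qquad W\oplus N\cong F .
\end{equation}
A linear morphism adds a complex bundle $K$ to $L,H,Y$, and a complex $G$-bundle to $N,Y,F$. Realizing over $\Delta^\bullet$ turns groupoids of bundles into topological groupoids of representations. So $|\bH_x|$ is the homotopy orbit space $\cQ_{h\cV}$. Here $\cV=\mathrm{Vect}_\C\times\mathrm{Rep}_\C(G)$ under direct sum, and $\cQ$ is the homotopy fibre product of topological groupoids described by \eqref{eq:linear}.

Let $\cQ^{\mathrm{gp}}$ be the same fibre product, with every groupoid group completed. Each of these group completions is the telescope for the action of $(\C,\C[G])\in\cV$, since every representation is a summand of a multiple of the regular one. Telescopes commute with fibre products, so $\cQ^{\mathrm{gp}}$ is the telescope of $\cQ$. An element of $\cV$ acts on the homotopy orbits by an equivalence, and therefore $\cQ_{h\cV}\simeq(\cQ^{\mathrm{gp}})_{h\cV}$.

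In $\cQ^{\mathrm{gp}}$, the second equivalence of \eqref{eq:linear} determines $N$, and the first becomes $V-W\simeq(Y-F-H)+(H-L)$. The stalk of virtual bundles at $x$ is the space of virtual $G$-representations. Hence \eqref{eq:modelor} and the pair $(H,F)$ define an equivariant equivalence
\[
\cQ^{\mathrm{gp}}\simeq\Or_x\times\cV^{\mathrm{gp}},
\]
with trivial action on $\Or_x$. Since $(\cV^{\mathrm{gp}})_{h\cV}$ is contractible, the first claim follows. For the second, use the same argument with $N=F=0$ and $\cV=\mathrm{Vect}_\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vfc}]
By Lemmas~\ref{lem:unf} and~\ref{lem:stalk}, $\cH$ has contractible stalks. By Lemma~\ref{lem:local}, the map of Proposition~\ref{prop:class} factors through a monoidal map $\theta\colon\ast\to\Phi$. On manifolds, the models with $F=0$ and $B=0$ give a presheaf $\cH^0\to\cH$ which also has contractible stalks, by Lemma~\ref{lem:stalk}. The map $\theta$ agrees with the fundamental class on $\cH^0$, and hence agrees with it by the uniqueness in Lemma~\ref{lem:local}.
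\end{proof}

\section{Collars and bordism}\label{sec:collars}

We apply $\theta$ to objects with corners by attaching outer collars, a device also used in \cite{AB21,BX22b}. A derived orbifold \emph{with faces} has charts $[0,\infty)^c\times V/G$. Its boundary is a union of faces $\partial_\ell X$, labelled by a finite set $\Lambda$, such that the $c$ coordinate hyperplanes of a chart belong to distinct faces. A \emph{defining function} for $\partial_\ell X$ is a smooth $\rho_\ell\colon X\to[0,\infty)$ which vanishes precisely on this face, with nonzero normal derivative.

Fix a smooth function $\chi\colon\R\to[0,\infty)$ which vanishes on $[0,\infty)$ and maps $(-\infty,0)$ diffeomorphically onto $(0,\infty)$. Given defining functions, put
\[
\widehat X=\{(x,t)\in X\times\R^\Lambda:\rho_\ell(x)=\chi(t_\ell)\text{ for all }\ell\}.
\]
In a chart whose corner coordinates are the relevant $\rho_\ell$, this is an open subset of $\R^c\times V/G$. So $\widehat X$ is a smooth orbifold without boundary. Pulling back $E$ and $s$ gives a derived orbifold $\widehat\X$. Replacing each $t_\ell$ by its positive part identifies its zero set with
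\begin{equation}\label{eq:hatZ}
\widehat Z=\{(z,t)\in Z\times[0,\infty)^\Lambda: z\in\partial_\ell Z\text{ whenever }t_\ell>0\}.
\end{equation}
The open subset $\{t_\ell>0\}$ of $\widehat\X$ is $\widehat{\partial_\ell\X}\times(0,\infty)$, and we identify $(0,\infty)$ with $\R$ by the logarithm. The construction preserves products. It also preserves stabilizations whose defining functions are pulled back along $\pi$, because for these it is a base change.

The exact sequence
\[
0\to T\widehat X\to TX\oplus\R^\Lambda\xrightarrow{d\rho-d\chi}\R^\Lambda\to0
\]
is compatible with products, faces and such stabilizations, and its splittings form a convex set. It therefore identifies $T\widehat\X$ coherently with the pullback of $T\X$, so that $\partial/\partial t_\ell$ corresponds to the outward normal of $\partial_\ell X$. In particular, orientations of $\X$ induce orientations of $\widehat\X$.

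\begin{proof}[Proof of Corollary~\ref{cor:split}]
Let $\X$ be stably complex of virtual dimension $d$, with $Z$ compact. It has an orientation with $v=\R^d$. A map $Z\to S$ lands in a finite subcomplex $S_0$, and $\Gamma_c(S_0)$ is the Spanier--Whitehead dual of $\Sigma^\infty_+S_0$. The composite
\[
S^d\wedge\Gamma_c(S_0)\to S^d\wedge\Gamma_c(Z)\xrightarrow{\theta}MU
\]
thus defines a class in $MU_d(S)$. By Theorem~\ref{thm:vfc}, this class is additive, multiplicative, and invariant under shrinking and stabilization. For a closed manifold it is the usual bordism class.

Suppose $\X$ bounds $\X'$ over $S$, with $Z'$ compact. Then $\theta_\X$ is the restriction of $\theta_{\widehat\X'}$ to the collar $Z\times(0,\infty)$. The complement of the collar is $Z'$, so the composite
\[
\Gamma_c(Z')\to\Gamma_c(Z)\simeq\Sigma\Gamma_c(Z\times(0,\infty))\to\Sigma\Gamma_c(\widehat Z')
\]
is null, and the class of $\X$ vanishes. We obtain a natural multiplicative left inverse $d\Omega^U_*(S)\to MU_*(S)$. It commutes with the suspension isomorphisms, because these are induced by taking the product with a circle.
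\end{proof}

\section{Flow categories}\label{sec:flow}

For integers $j\leq l$, we write $(j,l]=\{j+1,\dots,l\}$. Derived orbifolds are regarded as germs along their zero sets.

\begin{definition}\label{def:flow}
A \emph{flow $n$-simplex} $\sigma$ has a set of objects $P=P_0\sqcup\dots\sqcup P_n$, a function $a\colon P\to\R$, and a virtual vector space $V_p$ for each object. For $p\in P_j$ and $r\in P_l$ with $j\leq l$, it has a derived orbifold with faces $\X(p,r)$, with compact zero set $Z(p,r)$. We write $p<r$ if $Z(p,r)\neq\emptyset$. The following conditions and further data are required.
\begin{enumerate}
\item The relation $<$ is a strict partial order. For each $p$ and $c$, only finitely many $r>p$ have $a(r)<c$. The differences $a(r)-a(p)$ for $p<r$ are bounded below, and are non-negative when $j=l$.
\item The faces of $\X(p,r)$ are labelled by the finite set $\Lambda(p,r)$ of objects $q$ with $p<q<r$ and integers $k$ with $j<k<l$. The face $\partial_q\X(p,r)$ is given the structure of a stabilization of $\X(p,q)\times\X(q,r)$. These structures respect the remaining labels and are associative.
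\item There are complex virtual bundles $I(p,r)$ of rank zero and stable isomorphisms
\[
T\X(p,r)+\R^{\{r\}}\cong I(p,r)+V_p-V_r+\R^{(j,l]}.
\]
Over $\partial_q\X(p,r)$ these are identified, associatively, with the sum of the data for $(p,q)$ and $(q,r)$. Here $\R^{\{q\}}$ is matched with the outward normal.
\end{enumerate}
The face $d_k\sigma$ is obtained by deleting $P_k$ and, when $j<k<l$, replacing $\X(p,r)$ by $\partial_k\X(p,r)$, whose outward normal is cancelled against $\R^{\{k\}}$. This defines the semi-simplicial set $\Flow$.

For an edge from a flow category to itself, write $p'\in P_1$ for the copy of $p\in P_0$. We call the edge a \emph{diagonal bimodule} if each $\X(p,p')$ is a point, and $p<r'$ implies $p\leq r$.
\end{definition}

\begin{rem}\label{rem:unwrap}
This is the notion of \cite{AB24} in graded form, up to the sign convention for normals. There, the components of a morphism space carry an energy, which is additive, bounded below and proper on the zero set, and $I$ may have any rank. A simplex of that kind with finitely many objects gives one of ours as follows. Take as objects the triples $(p,m,a)\in P\times\mathbb Z\times\R$, with virtual vector space $V_p+\C^m$. Between $(p,m,a)$ and $(r,m',a')$, take the components with $\rk I=m-m'$ and energy $a'-a$. Properness gives (1). In particular $p<p$ is impossible, since it would produce corners of unbounded codimension in a compact set. This construction commutes with face maps. It takes the unit bimodules of \cite{AB24}, which consist of a point at each object and of copies of $\X(p,r)\times[0,1]$, to diagonal bimodules.
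\end{rem}

We set $\rho_\ell=1$ on $\X(p,r)$ when $\ell\notin\Lambda(p,r)$.

\begin{lem}\label{lem:rho}
One can choose defining functions for all flow simplices, compatibly with face maps, so that for $\ell\neq q$ the restriction of $\rho_\ell$ to $\partial_q\X(p,r)$ is pulled back from the product of the functions $\rho_\ell$ on $\X(p,q)$ and $\X(q,r)$.
\end{lem}
\begin{proof}
We induct on $n$, and then on the size of $\Lambda(p,r)$. Unless $p\in P_0$ and $r\in P_n$, the functions are given by a face of the simplex. In the remaining case, $\rho_\ell$ is prescribed on all faces of $\X(p,r)$ other than $\partial_\ell$. The prescriptions agree on intersections, by associativity and induction.

In a chart, write them as $x_\ell e^g$, where $x_\ell$ is the coordinate defining $\partial_\ell$, or $1$ if the chart misses this face. Compatible smooth functions $g$ on coordinate hyperplanes extend, by inclusion--exclusion of the coordinate projections. A partition of unity patches the resulting local defining functions.
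\end{proof}

We fix such a choice. For a flow simplex $\sigma$, the derived orbifold $\widehat\X(p,r)\times(0,\infty)$ is an object of $\cK^U$ with $v=V_p-V_r+\R^{(j,l]}$. The open subsets $\{t_q>0\}$ define associative composition morphisms between these objects. The open subsets $\{t_k>0\}$ define morphisms from the objects for $d_k\sigma$ to those for $\sigma$, with $L=\R^{\{k\}}$.

Let $\cC_\sigma$ be the spectral category with objects $P$, with $\cC_\sigma(p,p)=\Sph$, and with
\[
\cC_\sigma(p,r)=S^{\R^{(j,l]}}\wedge\Gamma_c\bigl(\widehat Z(p,r)\times(0,\infty)\bigr)\qquad\text{for }p<r .
\]
The other mapping spectra are zero. Since $\theta$ is monoidal, the maps $\theta\colon S^{V_p-V_r}\wedge\cC_\sigma(p,r)\to MU$ make
\[
\cM(p)=MU\wedge S^{V_p}
\]
into a covariant $\cC_\sigma$-module with values in $\Mod_{MU}$. Since $\theta$ is natural, this is compatible with face inclusions.

We next define a contravariant module, modelled on the unstable cells of Morse theory. A \emph{tail} is an upward closed subset $Q\subset P$ which contains $\{a\geq c\}$ for some $c$. For $p\in P_j$, let $W_Q(p)$ be the union of one stratum for each $q\geq p$ outside $Q$. For $q\in P_k$, the stratum is
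\begin{equation}\label{eq:strata}
\begin{cases}
\widehat Z(p,q)\times(0,\infty)^{\{q\}}\times[0,\infty)^{(k,n]}&\text{if }q>p,\\
[0,\infty)^{(j,n]}&\text{if }q=p.
\end{cases}
\end{equation}
Using \eqref{eq:hatZ}, a point is a pair $(z,t)$, where $t$ is a non-negative function on objects and integers, $q$ is the last object in its support, and $z\in Z(p,q)$.

There are finitely many strata, and we attach them in increasing order of $q$ by allowing $t_q=0$. When $t_q=0$, let $q'$ be the last object remaining in the support of $t$. We keep $t$ and the component of $z$ in $Z(p,q')$, and we forget $z$ entirely if there is no such $q'$. This attaching map is continuous on each of the closed pieces of $\widehat Z(p,q)$ given by a corner times an orthant. It is proper because $Z(p,q)$ is compact. Hence $W_Q(p)$ is locally compact Hausdorff.

By inspection of the strata, we have the following open subsets of $W_Q(p)$, for $q>p$ and $j<k\leq n$:
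\begin{align*}
\{t_q>0\}&=\widehat Z(p,q)\times(0,\infty)\times W_Q(q),\\
\{t_k>0\}&=W^{d_k\sigma}_{Q\setminus P_k}(p)\times(0,\infty).
\end{align*}
The first makes $\cW_Q(p)=S^{\R^{(j,n]}}\wedge\Gamma_c(W_Q(p))$ a contravariant $\cC_\sigma$-module, and the second makes it natural for face inclusions. For tails $Q\subset Q'$, the subspace $W_{Q'}(p)\subset W_Q(p)$ is closed, which gives a map $\cW_Q\to\cW_{Q'}$. All these maps come from strictly compatible open and closed embeddings. So
\[
\cF_Q(\sigma)=\cM\otimes_{\cC_\sigma}\cW_Q\in\Mod_{MU}
\]
is functorial for face inclusions and for enlarging $Q$. We write $\cF_{Q'/Q}$ for the fibre of $\cF_Q\to\cF_{Q'}$.

\begin{lem}\label{lem:cells}
If $Q'\setminus Q=\{q\}$, then $\cF_{Q'/Q}(\sigma)$ is $MU\wedge S^{V_q}$ when $q\in P_n$, and zero otherwise. For every tail $Q$, the inclusion of the last vertex $\sigma_n$ induces an equivalence $\cF_{Q\cap P_n}(\sigma_n)\to\cF_Q(\sigma)$.
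\end{lem}
\begin{proof}
Let $q\in P_k$. The fibre of $\cW_Q\to\cW_{Q'}$ is given by $\Gamma_c$ of the stratum of $q$. By \eqref{eq:strata}, it is
\[
\cC_\sigma(-,q)\wedge S^{\R^{(k,n]}}\wedge\Gamma_c\bigl([0,\infty)^{(k,n]}\bigr).
\]
This is the free module on $q$ if $k=n$, and zero otherwise. The first claim follows.

By Definition~\ref{def:flow}(1), $\cF_Q$ is the filtered colimit of the $\cF_{Q'/Q}$ with $Q'\setminus Q$ finite. Each of these is filtered by adding one object at a time. The last vertex inclusion respects these filtrations and is the identity on the nonzero graded pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $Q_c(\sigma)$ be the upward closure of $\{a\geq c\}$, and put $\cF_c(\sigma)=\cF_{Q_c(\sigma)}(\sigma)$. For a face $\sigma'$ we have $Q_c(\sigma')\subset Q_c(\sigma)$. Hence $\sigma\mapsto\lim_{c\to\infty}\cF_c(\sigma)$ is a functor on the category of simplices of $\Flow$. By Definition~\ref{def:flow}(1), there is a constant $\kappa$ with
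\[
Q_c(\sigma_n)\subset Q_c(\sigma)\cap P_n\subset Q_{c-\kappa}(\sigma_n).
\]
Together with Lemma~\ref{lem:cells}, this shows that the functor inverts every face inclusion which preserves the last vertex.

For any semi-simplicial set $K$, such functors on the category of simplices correspond, via the last vertex map, to semi-simplicial maps $K\to\Mod_{MU}$. Indeed, both sides take cell attachments in $K$ to pullbacks and unions to limits. When $K$ is an $n$-simplex, the functor $\max$ from nonempty subsets of $[n]$ to $[n]$ has a fully faithful right adjoint, so it is the localization at these inclusions. This defines $\cF$.

The cells in (1) are given by Lemma~\ref{lem:cells}. Suppose $p<r$ with no object in between, and choose tails with $Q'\setminus Q=\{p,r\}$. The strata of $p$ and $r$ in $W_Q(p)$ form the open cone on $Z(p,r)$. The boundary map of this cone is the unit $\Sph\to\Gamma_c(Z(p,r))$. The attaching map is its composite with $\theta$, which up to sign is the class from Corollary~\ref{cor:split}.

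For (2), let $\sigma$ be a diagonal bimodule. We must show that the inclusion of the first vertex $\sigma_0$ induces an equivalence. Each tail of $\sigma_0$, together with its copy in $P_1$, is a tail of $\sigma$, and $Q_c(\sigma)$ arises in this way from $Q_c(\sigma_0)$. Filtering as in Lemma~\ref{lem:cells}, we reduce to the subquotient for a single pair $\{p,p'\}$. The strata of $p$ and $p'$ in $W_Q(p)$ form a line, made of a point and the two open rays $\{t_1>0\}$ and $\{t_{p'}>0\}$. Each ray induces an equivalence on $\Gamma_c$. The map in question is therefore, up to sign, the action map
\[
\cM(p)\wedge\cC_\sigma(p,p')\to\cM(p'),\qquad\text{where }\cC_\sigma(p,p')\simeq\Sph .
\]
By Theorem~\ref{thm:vfc}, this is given by the fundamental class of an oriented line, which is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ham}]
By \cite[Theorem 1.6]{AB24} and its proof, the flow simplices of that paper form a quasi-category whose identities are the unit bimodules. Remark~\ref{rem:unwrap} and Theorem~\ref{thm:flow} give a semi-simplicial map from the full subcategory on flow categories with finitely many objects to $\Mod_{MU}$, and this map takes identities to equivalences. It is thus quasi-unital by \cite[Remark 6.8]{Old}, and determines a functor by \cite[Theorem 1.3]{Old}, or by \cite{Tan}.

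By \cite[Proposition 1.11]{AB24}, a nondegenerate Hamiltonian on a closed symplectic manifold determines a complex oriented derived orbifold flow category. Its objects are the finitely many periodic orbits, and its equivalence class does not depend on choices. Its image under the functor is the Floer homotopy type.
\end{proof}

\end{document}
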